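\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bdim}{\operatorname{bdim}}
\newcommand{\cgR}{\mathcal{R}}
\newcommand{\cgX}{\mathcal{X}}
\newcommand{\cgY}{\mathcal{Y}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\quad}

\title[BOOLEAN DIMENSION AND EXCLUDED MINORS]{Posets with Bounded Genus or $K_7$-Minor-Free\\ Cover Graphs Have Bounded Boolean Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boolean dimension is known to be bounded for posets whose cover graphs have bounded tree-width, and for posets with a planar cover graph and a unique minimal element. In this paper, we show that it is bounded for every minor-closed class of cover graphs whose structure theorem needs no vortices. This includes all graphs of bounded genus and all $K_7$-minor-free graphs. For an arbitrary excluded minor, we show that a poset with $n$ elements has Boolean dimension $O(\log\log n)$.
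\end{abstract}

\maketitle

\section{Introduction}

A \textit{Boolean realizer} of a binary relation $R$ on a finite set $V$ consists of linear orders $L_1,\dots,L_d$ on $V$ and a Boolean function which decides $R(u,v)$, for all distinct $u$ and $v$, from the $d$ answers to the questions ``is $u<v$ in $L_i$?'' The \textit{Boolean dimension} $\bdim(P)$ of a poset $P$ is the least $d$ for which its order relation has such a realizer~\cite{GNT,NP}. It is at most the dimension of $P$, and its maximum over posets with $n$ elements is $\Theta(\log n)$~\cite{NP}.

Kelly~\cite{Kelly} showed that planar posets can have arbitrarily large dimension, and in 1989, Ne\v{s}et\v{r}il and Pudl\'ak~\cite{NP} asked whether their Boolean dimension is bounded. This is one of the three conjectures which motivated the work of Bir\'o, Bosek, Smith, Trotter, Wang and Young~\cite{AFB} on posets that are accessible from below. The first of the three, on standard examples in planar posets, has since been proved~\cite{PD1,PD2}. For Boolean dimension, bounds are known when the cover graph has bounded tree-width~\cite{FMM}, when the poset has bounded clique-width~\cite{JMPW}, and when the cover graph is planar and there is a unique minimal element~\cite{BMT}.

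Our main goal is to bound Boolean dimension for graphs built from surfaces by adding apex vertices and taking clique-sums. Recall that a \textit{torso} of a tree-decomposition is obtained from the graph induced on a bag by making a clique of its intersection with each neighboring bag. The \textit{adhesion} is the largest size of such an intersection.

\begin{theorem}\label{thm:main}
For every $k$ there is a $d$ with the following property. If the cover graph of a poset $P$ has a tree-decomposition of adhesion at most $k$ in which every torso has Euler genus at most $k$ after the deletion of at most $k$ vertices, then $\bdim(P)\le d$.
\end{theorem}

Thilikos and Wiederrecht~\cite{TW} proved that the $H$-minor-free graphs have such decompositions, with $k$ depending only on $H$, exactly when $H$ is a minor of a \textit{shallow vortex grid}. They also showed that $K_7$ is such a minor.

\begin{corollary}
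Boolean dimension is bounded for posets whose cover graphs exclude a fixed minor of a shallow vortex grid. In particular, it is bounded when the cover graph is $K_7$-minor-free, and when it embeds in a fixed surface.
\end{corollary}

When vortices are present, we do not obtain a constant. However, we improve the general bound exponentially.

\begin{theorem}\label{thm:minor}
For every $t$, a poset with $n$ elements and a $K_t$-minor-free cover graph has Boolean dimension $O_t(\log\log n)$.
\end{theorem}

The clique-sums in Theorem~\ref{thm:main} are a real obstacle. A piece hanging from a torso may be left through one vertex and entered through another, but our recursion can give it only one position in each linear order. So for the torsos we must prove a stronger statement, about edges in place of vertices (Proposition~\ref{pro:ties}).

The next section develops tools which do not involve posets. Both theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:close} explains what remains open. We make no attempt to compute the constants.

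\section{Background Material}\label{sec:back}

\textit{Bounded} always means bounded in terms of the fixed parameters, such as $k$ and~$t$. A relation is \textit{simple} if it has a Boolean realizer of bounded size. A relation between two sets $V$ and $V'$ is \textit{weakly simple} if it is simple as a relation on their disjoint union. Equivalently, it is a Boolean function of boundedly many comparisons $\alpha(u)<\beta(v)$, where $\alpha$ and $\beta$ are real functions. We say that a quantity depending on $(u,v)$ can be \textit{determined} if it has boundedly many values and each value defines a simple relation. The following facts will be used freely.

\begin{enumerate}
\item[(S1)] Restrictions and bounded Boolean combinations of simple relations are simple.
\item[(S2)] For $X\subseteq V$, we can determine whether $u\in X$. Compare an order listing $X$ first with the order obtained by swapping $X$ and $V-X$, and with the order obtained by reversing $X$.
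\item[(S3)] If $R$ is simple and $\pi$ is a map, then $R(\pi(u),\pi(v))$ is simple. One refines the orders on the fibers of $\pi$, using two opposite refinements to detect $\pi(u)=\pi(v)$. Hence $R(\pi(u),\pi'(v))$ is weakly simple for any two maps $\pi,\pi'$.
\item[(S4)] If $V$ is split into boundedly many classes, and $R$ is simple on each class and weakly simple between any two classes, then $R$ is simple.
\end{enumerate}

An element may be eligible only as a first argument of $R$, or only as a second argument. We then say it has \textit{one role}. By (S4), such elements require only weak simplicity.

\subsection{Trees}

For distinct leaves $u,v$ of a rooted tree, let $u\wedge v$ be their lowest common ancestor, and let $u'$ and $v'$ be its children above $u$ and $v$. A \textit{system of classes} partitions the leaves below each node into boundedly many numbered classes, so that each class at a node is contained in a class at its parent. The next lemma is close to the color detection tools of~\cite{FMM}, and to the use of Colcombet's theorem~\cite{Col} in~\cite{JMPW}.

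\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item If each node $t$ carries a simple relation $R_t$ on its children, then $R_{u\wedge v}(u',v')$ is a simple relation on the leaves. In particular, labels from a bounded set on $u\wedge v$, $u'$ and $v'$ can be determined.
\item Given a system of classes, the number of the class of $u$ at $u'$ can be determined.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take realizers of the same size for all $R_t$. Their $i$-th orders combine lexicographically into an order on the leaves in which $u,v$ compare as $u',v'$ do. Only boundedly many Boolean functions occur. To test whether $u\wedge v$ uses a given one, reverse the first order at exactly the nodes which use it, and compare with the unreversed order.

(2) We use induction on the maximum number $k$ of classes, the case $k=1$ being trivial. Lengthen the edges at the leaves into long paths, with one class at each new node. Note that the statement for $k$ also yields the class of $u$ two levels below $u\wedge v$, and the label of that node. Indeed, contract every second level of edges, in both possible ways, and choose between them by the parity of the depth of $u\wedge v$.

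Let $k\ge2$. An edge is \textit{tight} if its lower end has $k$ classes and these lie in $k$ different classes at its upper end. Renumber the classes from the root down so that tight edges preserve numbers. By (1), the old number at $u'$ can be recovered from the new one. Now contract all tight edges. At each remaining edge, classify the leaves below it by their classes at its original upper end. This gives a system with at most $k-1$ classes on the new tree. The number we seek is the class of $u$ at the upper end of the first non-tight edge on the way from $u'$ down to $u$. In the new tree, the lower end of this edge is one or two levels below $u\wedge v$, according as the edge above $u'$ is tight or not. So induction applies.
\end{proof}

A \textit{window} is a subtree consisting of internal nodes. Its \textit{frontier} consists of the nodes outside it whose parents are in it.

\begin{lemma}\label{lem:window}
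Consider a rooted tree with a system of classes and a family of windows, with each node in boundedly many windows. For each window $\Omega$, let $R_\Omega$ be a weakly simple relation from the leaves below one child of the top of $\Omega$ to the leaves below another child. Suppose that $R_\Omega(u,v)$ depends only on the classes of $u$ and $v$ at the frontier of $\Omega$. Then the union of the $R_\Omega$ is simple.
\end{lemma}

\begin{proof}
Color the windows greedily from the root down, with boundedly many colors, so that windows of one color are disjoint. Fix a color and contract its windows. If $R_\Omega(u,v)$ holds, then $u\wedge v$ is now the node $\Omega$, whose children form the frontier. Once the numbers of the two classes are fixed, $R_\Omega$ becomes a weakly simple relation between two disjoint sets of children. Apply Lemma~\ref{lem:tree}.
\end{proof}

\subsection{Twin-width}

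A \textit{cell} $X\times Y$ is \textit{mixed} for a relation $R$ if $R$ is not constant on it. We say $R$ has \textit{twin-width} at most $d$~\cite{TW1} if $\{V\}$ can be refined to singletons, splitting one part in two at each step, so that at all times each part forms mixed cells with at most $d$ other parts.

\begin{lemma}\label{lem:tww}
A relation of bounded twin-width is simple.
\end{lemma}

\begin{proof}
We first prove a bipartite statement. Let $R$ be a relation between rows and columns. Suppose both sets are refined from the trivial partition to singletons at times $0,\dots,m$, each part splitting in at most two at each step. Suppose that at all times each row part is in at most $D$ mixed cells, and each column part is in at most $d$. We show by induction on $d$ that $R$ is weakly simple. We may assume $R$ is not constant, so $d\ge1$.

Form the tree whose nodes are the pairs $(j,X)$, with $X$ a row part at time $j$. Its leaves are the rows. For each column $v$, take the last time $j$ at which its part is in a mixed cell, say with $X$, and add $v$ as a leaf child of $(j,X)$. At every ancestor $(j',X')$ of $v$, the part of $v$ at time $j'$ forms a mixed cell with $X'$. So we obtain a system with at most $D+1$ classes by putting the rows in one class and grouping the columns by their current parts.

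If a column $v$ is a child of $u\wedge v$, then $R(u,v)$ depends only on $v$ and on which of at most two row parts is $u'$. Lemma~\ref{lem:tree} handles these pairs. Every other pair belongs to a set $X\times Y^*$, where $(i,X)$ and $(i,\tilde X)$ are siblings and $Y^*$ is a class of columns at $(i,\tilde X)$. Let $R_\Omega$ be the restriction of $R$ to this set. A column part which meets $Y^*$ and is in some mixed cell is also in a mixed cell with a part inside $\tilde X$. So $R_\Omega$ satisfies our hypothesis with $d-1$, and it is weakly simple.

The window $\Omega$ consists of the parent of $(i,X)$ and the following nodes. Whenever $X'\subseteq X$ and $Y'$ form a mixed cell at a time $j\ge i$, we include $(j,X')$ if $Y'$ meets $Y^*$, and we include every node $(j,\tilde X')$ above a column of $Y'\cap Y^*$. The triple $(X',Y',\tilde X')$ identifies $\Omega$, and both $X'$ and $\tilde X'$ form mixed cells with $Y'$. Hence each node is in at most $2Dd+2D$ windows. By construction, the members of a class at the frontier behave alike in $R_\Omega$. Lemma~\ref{lem:window} completes the induction.

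Now let $R$ have bounded twin-width, and use the tree of its parts, indexed by time, with one class per node. When a part splits into $X$ and $\tilde X$, let $R_\Omega=R\cap(X\times\tilde X)$, and similarly with the sides exchanged. This relation is weakly simple by the bipartite statement. Its window consists of the part being split and the later parts on either side which form a mixed cell with a part on the other side. Lemma~\ref{lem:window} applies again.
\end{proof}

A matrix with ordered rows and columns is \textit{tame} if there are bounded $k$ and $k'$ such that, whenever the rows and the columns are each divided into $k$ intervals, some cell has at most $k'$ distinct rows. This is bounded \textit{grid rank}. By Ramsey's theorem, superimposing boundedly many tame matrices gives a tame matrix. Ordered structures of bounded grid rank have bounded twin-width~\cite{TW4}, and first-order interpretations preserve bounded twin-width~\cite{TW1}. So Lemma~\ref{lem:tww} gives the following.

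\begin{proposition}\label{pro:FO}
A relation on a linearly ordered set is simple if it is defined by a fixed first-order formula from the order, some subsets and some tame relations.
\end{proposition}

A relation $C$ on an ordered set is \textit{Monge} if $C(u,v)$ and $C(u',v')$ imply $C(u,v')$ and $C(u',v)$ whenever the four points are distinct and $\{u,v\}$ alternates with $\{u',v'\}$. A non-crossing relation is vacuously Monge.

\begin{lemma}\label{lem:monge}
Let $C$ be Monge. In every $6\times6$ division, some cell has disjoint row and column intervals and has all its non-zero rows equal. In particular, $C$ is tame.
\end{lemma}

\begin{proof}
Three consecutive row intervals all precede, or all follow, three consecutive column intervals. We may assume that the first and last diagonal cells among these nine contain pairs $(u_1,v_1)$ and $(u_3,v_3)$ of $C$. If $(u,v)$ and $(u',v')$ are pairs of $C$ in the middle cell, we obtain in turn $C(u,v_1)$, $C(u_3,v')$ and $C(u,v')$.
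\end{proof}

Let $T$ be a rooted tree in a plane graph. A clockwise walk around $T$ orders the \textit{darts}, or half-edges, at the vertices of $T$. We call this order the \textit{tour} of $T$. The darts of each subtree form an interval. Three relations on darts are non-crossing: joining the two darts of an edge, joining a dart to the first dart at its vertex, and joining the first and last darts of a subtree. So formulas in Proposition~\ref{pro:FO} may speak of the vertices of $T$, the edges between them, and ancestors in $T$.

\subsection{Non-piercing Families}

A family $\cgX$ of non-empty subsets of an ordered set $Z$ is \textit{non-piercing} if, for $X,Y\in\cgX$, two points of $Y-X$ never alternate with two points of $X$. The \textit{hull} of $X$ is the interval $[\min X,\max X]$.

\begin{lemma}\label{lem:NP}
Let $\cgX$ be non-piercing, and let $M$ be a relation on $Z$ defined as in Proposition~\ref{pro:FO}. Then the following relation between $X\in\cgX$ and $w\in Z$ is weakly simple: $w$ is in the hull of $X$, and $M(z,w)$ holds for some $z\in X$.
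\end{lemma}

\begin{proof}
By symmetry, it suffices to consider $z\ge w$. Let $h(z)$ be the largest maximum of a member containing $z$, and let $\rho=\max X$. If $z$ is in the hull of $X$ and $h(z)>\rho$, then $z\in X$, since the family is non-piercing. So $X$ consists of $\rho$, the points of its hull with $h(z)>\rho$, and the set $X^\circ=\{z\in X:z<\rho=h(z)\}$. We show that $h$ is tame, and that each $X^\circ$ is the union of a row of one tame matrix and a row of another. Adding these rows to the ordered set, Proposition~\ref{pro:FO} then finishes the proof.

We cannot have $z_1<z_2<z_3<h(z_1)<h(z_3)<h(z_2)$. For let $X_i$ contain $z_i$ and have maximum $h(z_i)$. Then $z_3\in X_1$, so $z_1,z_3\in X_1-X_2$ alternate with $z_2,h(z_2)\in X_2$. Since $h(z)\ge z$, every $6\times6$ division of the matrix of $h$ has a zero cell.

Fix $\rho$, and let $\cgY$ consist of the sets $X^\circ\cup\{\rho\}$ with $\max X=\rho$. As they all contain $\rho$, any $X,Y\in\cgY$ satisfy:
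\begin{equation}\label{eq:gap}
\text{no point of $X$ lies between two points of $Y-X$.}
\end{equation}
Write $X\prec Y$ if the first point where they differ is in $X$. Let $u(X)$ be the last point $u\notin X$ such that some member of $\cgY$, called a \textit{witness}, contains $u$ and agrees with $X$ before $u$. Put $u(X)=-\infty$ if there is none. The \textit{head} of $X$ is its part before $u(X)$, and the \textit{tail} is the rest of $X-\{\rho\}$. Let $y(X)$ be the first point of $X$ after $u(X)$. Below we suppose that every cell of a division has at least three distinct rows. The row intervals are $R_1,R_2,\dots$ and the column intervals are $C_1,C_2,\dots$.

\step{Tails.} Order the tails by $y(X)$, breaking ties by $\prec$. Let $X$ come before $X'$, and put $y=y(X)$ and $y'=y(X')$. We claim that $X-X'$ has no point after $y'$. Otherwise, by \eqref{eq:gap}, it has none before $y'$. This rules out $X\prec X'$, since then the first difference is at most $u(X')$. So $X'\prec X$, $y<y'$, and the first difference $w\in X'-X$ is before $y$. Also $y\in X'$, so $y<u(X')$. A witness for $X'$ contains $w$ and $u(X')$, and \eqref{eq:gap} gives $u(X')\in X$. This is a point of $X-X'$ before $y'$, which proves the claim.

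The cell $R_3\times C_1$ is non-zero, so the rows in $R_1\cup R_2$ increase under inclusion on $C_2\cup C_3\cup C_4$. Let $X$ and $X'$ be the first and last rows in $R_2$. Then $X$ meets $C_3$, while $X'-X$ meets $C_2$ and $C_4$. This contradicts \eqref{eq:gap}.

\step{Heads.} Let $X\prec X'$, and let $p\in X'$ come after their first difference. Applying \eqref{eq:gap} to $X$, $X'$ and a witness for $X$, we get:
\begin{enumerate}
\item[(a)] $X-X'$ has no point after $p$.
\item[(b)] If $p<u(X)$, then $u(X)\in X'$, and hence $X'-X$ has no point before the last point of the head of $X$.
\end{enumerate}
Order the heads by the rule defining $\prec$. Heads in non-consecutive row intervals first differ no later than $C_1$. Take $X$ in $R_1$ whose head meets $C_4$, and $X''$ in $R_5$ whose head meets $C_2$. Let $X'$ be any row in $R_3$ whose head meets $C_3$, say in $p'$. Then $X\prec X'\prec X''$.

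By (a), $X'\cap C_3\subseteq X''$. By (b), $X''\cap C_3\subseteq X$ and $u(X')\in X''$. If $u(X')$ were in $C_3$, it would be in $X$, and then in $X'$ by (a). So it lies beyond $C_3$. A point of $X''\cap C_3$ is in $X'$, by (b) if it is before $p'$, and by (a) if it is after $p'$. Thus the head of $X'$ agrees with $X''$ on $C_3$. So $R_3\times C_3$ has at most two distinct rows, a contradiction.

\medskip
Finally, list the heads, or the tails, for all $\rho$, in increasing order of $\rho$. We have shown that no single $\rho$ fills five consecutive row intervals. So row intervals six apart share no value of $\rho$. A non-zero entry in column $z$ has $\rho=h(z)$. Therefore a large division yields a $6\times 6$ division of $h$ without a zero cell, which is impossible.
\end{proof}

\section{Proof of our Main Theorems}\label{sec:proof}

We work with acyclic digraphs, called \textit{dags}. Paths are directed, $u\le v$ means that there is a path from $u$ to $v$, and $U[u]=\{v:u\le v\}$.

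Suppose the underlying graph of a dag $G$ is a subgraph of a graph $H$. A \textit{tie} is an ordered pair $f=(s(f),t(f))$ of equal or adjacent vertices of $H$. The \textit{tie relation} holds for $(f,g)$ when $s(f)\le t(g)$ in $G$. Its restriction to the ties $(v,v)$ is the order of $G$.

\begin{proposition}\label{pro:ties}
If $H$ has bounded Euler genus after the deletion of boundedly many vertices, then the tie relation is simple.
\end{proposition}

Paths through a fixed vertex $w$ are handled by (S2), and a tie containing $w$ has at most one role once $w$ is deleted. So we may assume that $H$ itself has bounded genus. For each tie $f$, add a source $x_f$ and a sink $y_f$, with edges $x_fs(f)$, $t(f)y_f$ and $x_fy_f$. This does not raise the genus, and for $f\ne g$ the tie relation becomes $x_f\le y_g$. By Lemma~\ref{lem:tree}, we may assume that the resulting dag $G$ is connected.

\subsection{Unfolding}

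We use the unfolding of Streib and Trotter~\cite{ST}, as proposed in~\cite{AFB}. Add a source $x_0$ with one out-edge, and set $A_0=\{x_0\}$. Let $B_i$ consist of the unused vertices above a vertex of $A_i$, and let $A_{i+1}$ consist of the unused vertices below a vertex of $B_i$. The \textit{layers} $A_0,B_0,A_1,\dots$ partition $G$. Each initial union of layers is connected. It is a down-set if it ends with some $A_i$, and an up-set otherwise.

Therefore a path starting in $B_i$ stays in $B_i$, and a path starting in $A_i$ lies in $A_i\cup B_{i-1}$ or in $A_i\cup B_i$. Each $x_f$ is in some $A_i$, and then $y_f\in B_{i-1}\cup B_i$.

The planar case rests on the next lemma. In its setting, we call a relation $R$ between $A$ and $B$ \textit{good} if it is weakly simple and $R(x_f,y_g)$ is simple on $F$.

\begin{lemma}\label{lem:core}
Let $G$ be a plane dag with a source $x_0$ on the exterior face. Put $B=U[x_0]$, and suppose that every vertex of $A=V(G)-B$ reaches $B$. Let $F$ be a matching of edges $x_fy_f$, where $x_f\in A$ is a source and $y_f\in B$ is a sink of in-degree two. Then the relation $a\le b$ between $A$ and $B$ is good.
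\end{lemma}

\step{Reduction.} Lemma~\ref{lem:core} implies Proposition~\ref{pro:ties} when $H$ is planar.

\begin{proof}
Fix $i\ge1$. Contract the layers before $B_{i-1}$ to a single source, and delete the layers after $A_i$. By Lemma~\ref{lem:core} and (S4), the relation ``$x_f\in A_i$, $y_g\in B_{i-1}$ and $x_f\le y_g$'' is simple on the ties with $x_f\in A_i$ or $y_f\in B_{i-1}$. Each tie occurs for at most two values of $i$, and these are consecutive. So Lemma~\ref{lem:tree}, for a tree of height two, combines the relations for even $i$, and also those for odd $i$. For pairs with $x_f\in A_i$ and $y_g\in B_i$, contract the layers before $A_i$, delete those after $B_i$, and reverse all edges.
\end{proof}

\subsection{Two Planar Tools}

Let $T$ be a tree in a plane dag, directed away from its root. A vertex $a\notin T$ \textit{hits} $b\in T$ if some path from $a$ first meets $T$ at an ancestor of $b$, possibly $b$ itself.

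\begin{lemma}\label{lem:hit}
Hitting is weakly simple. If $F$ is a matching of edges $x_fy_f$ from sources outside $T$ to vertices of $T$, then ``$x_f$ hits $y_g$'' is simple on $F$.
\end{lemma}

\begin{proof}
Use the tour of $T$, and let $X(a)$ be the set of darts at which paths from $a$ first meet $T$. The complement of $T$ in the sphere is a disk, so two connected sets joining alternating darts must meet. Hence the non-empty sets $X(a)$ are non-piercing. Represent $b$ by one of its darts. If this dart is in the hull of $X(a)$, apply Lemma~\ref{lem:NP}.

Suppose it comes after $\max X(a)$. If a dart of $X(a)$ is at an ancestor $w$ of $b$, then the interval of $w$ contains $\max X(a)$. So $a$ hits $b$ exactly when $w^*(a)$ is an ancestor of $b$. Here $w^*(a)$ is the vertex closest to the root which carries a dart of $X(a)$ and whose interval contains $\max X(a)$. This condition is weakly simple. The remaining case is symmetric.

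For the second statement, relate the dart of $x_fy_f$ to every dart of $X(x_f)$. This relation is Monge: two alternating curves meet at a vertex of both paths, since $x_f$ and $x_g$ are sources. Apply Proposition~\ref{pro:FO}.
\end{proof}

Next consider a plane dag whose only source $x_0$ is on the exterior face. We use the left-most paths of~\cite{BMT} and the blocks of their shadows; see also~\cite{PD1}. Draw an extra edge entering $x_0$ from the exterior. When a path enters a vertex, we order the other edges there from left to right by going clockwise from the entering edge. Each vertex $v$ then has a left-most path $W_L(v)$ and a right-most path $W_R(v)$ from $x_0$. These paths form trees $T_L$ and $T_R$. The \textit{first} vertex of a set always refers to the left-to-right preorder of $T_L$.

The common vertices of $W_L(v)$ and $W_R(v)$ are the \textit{joints} of $v$. For a joint $c\ne x_0$, the \textit{block} $\beta(c)$ is the open region bounded by the two paths between the previous joint and $c$. It may be empty, and it depends only on $c$. The earlier part of $W_L(c)$ is outside the block, so $\beta(c)$ lies on the right of $W_L(c)$ and on the left of $W_R(c)$. Put $\Sigma(c)=U[c]\cap\beta(c)$, and let $\Sigma(x_0)$ consist of all vertices other than $x_0$.

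\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item[(B1)] If $v\not\le c$ and $U[v]$ meets $\beta(c)$, then $U[v]\subseteq\beta(c)$. In particular, $\Sigma(c)$ is an up-set.
\item[(B2)] Every vertex of $\Sigma(c)$ has $c$ as a joint. The vertices of $\beta(c)$ come after $c$ in the preorder, those of $\Sigma(c)$ first. If $c$ is a joint of a sink $b$ and $v\in\beta(c)$, then $v$ is right of $b$ in $T_L$ and left of $b$ in $T_R$, unless $v,b\in\Sigma(c)$.
\item[(B3)] If $c'\in\Sigma(c)$, then every vertex in the closure of $\beta(c')$ is in $\Sigma(c)\cup\{c\}$. Any two sets $\Sigma(c)$ are nested or disjoint.
\item[(B4)] Let $b$ be a sink in $\Sigma(c)$. Suppose $z\in U[c]$ is not on $W_L(b)\cup W_R(b)$, and is in no block of $b$ after $c$. Then $z\not\le b$, and $z$ is left of $b$ in $T_L$ or right of $b$ in $T_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every vertex on the boundary of $\beta(c)$ is at most $c$, which gives (B1).

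For $v\in\beta(c)$, the path $W_L(v)$ cannot leave $W_L(c)$ to the left. It would later meet the boundary of $\beta(c)$ and give a path to $c$ further left. So it leaves to the right if $v\notin U[c]$, and it passes through $c$ if $v\in U[c]$. At $c$, the edges outside $\beta(c)$ precede the edges inside. The same holds for $W_R$ with left and right exchanged, and (B2) follows.

If $c'\in\Sigma(c)$, then the boundary of $\beta(c')$ lies on paths from $c$ to $c'$. So it is in $\Sigma(c)\cup\{c\}$, and every vertex of $\beta(c')$ is above a boundary vertex. If $\Sigma(c)$ and $\Sigma(c')$ share a vertex, then $c$ and $c'$ are joints of it, and the later one is in the set of the earlier one. This proves (B3).

For (B4), take a path from $c$ to $z$. Let $w$ be its last vertex on $W_L(b)\cup W_R(b)$, and let $e$ be the next edge. Then $e$ enters no block of $b$ after $c$. We claim that $e$ leaves $W_L(b)$ to the left or $W_R(b)$ to the right. This is clear if $w$ is not a joint, or if $w=x_0$. At any other joint $w$, the edges leading to $b$ are all inside $\beta(w)$ or all outside it, by (B1). The two paths continue along the extreme ones, and the next block lies between them. An edge outside both blocks is therefore on the left of $W_L(b)$ or on the right of $W_R(b)$. When $b\in\Sigma(w)$, as happens for $w=c$, so is an edge inside $\beta(w)$ but outside the next block. This proves the claim, and (B4) follows from the extremality of $W_L$ and $W_R$.
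\end{proof}

By (B3), there is a tree $\cgR$ on the vertices in which $\Sigma(c)$ is the set of proper descendants of $c$. We write $r(v)$ for the parent of $v$ in $\cgR$.

Order the sinks from left to right in $T_L$, and let $\mu(v)$ be the first sink in $U[v]$. For a sink $m$, let $K_m$ be the component containing $m$ of the subgraph induced by $\{v:\mu(v)\ge m\}$. For every sink $b$,
\begin{equation}\label{eq:cell}
v\le b\quad\Longrightarrow\quad b\in K_{\mu(v)}\quad\Longrightarrow\quad \text{$\mu(v)$ is not right of $b$.}
\end{equation}

\begin{lemma}\label{lem:cell}
We can add edges without crossings, choose a rooted spanning tree and mark some vertices, so that $K_{\mu(v)}$ is the set of descendants of the nearest marked ancestor of $v$.
\end{lemma}

\begin{proof}
The set $C_m=\{v:\mu(v)=m\}$ is a connected subset of the up-set $K_m$. Every component of $K_m-C_m$ has the form $K_{m'}$, and we call $m$ the parent of $m'$.

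Suppose $m$ is not the first sink, and list the darts of edges entering $K_m$ in the order of the tour of $T_L-K_m$. The first of these edges is on $W_L(m)$, since $m$ is the left-most sink of $K_m$. So its head $v_m$ is in $C_m$.

Let $n$ be the parent of $m$. We claim that the first or the last dart in the list is at a vertex of $C_n$. Otherwise both of them, say $e_1$ and $e_2$, are outside $K_n$. Some dart between them is at a vertex $w\in C_n$. The path $W_L(w)$ enters $K_n$ along an edge $e$ into $C_n$, and $e$ lies between $e_1$ and $e_2$ in the tour. The first edge $e_0$ entering $K_n$ also leads to $C_n$, and it precedes $e_1$. So the disjoint connected sets $C_n$ and $K_m$ are attached to the tree $T_L-K_n$ in the alternating order $e_0,e_1,e,e_2$. This contradicts planarity.

The first and last edges in the list are consecutive around $K_m$. Hence we can draw a new edge from $C_n$ to $v_m$, following one of these edges and then the boundary of $K_m$. Do this in decreasing order of $|K_m|$. Earlier new edges have no end in $K_m$, so by drawing closely we create no crossing. The new edges, with spanning trees of the sets $C_m$, form the required tree. We mark its root $x_0$ and the vertices $v_m$.
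\end{proof}

\subsection{Proof of Lemma~\ref{lem:core}}

By adding pendant sinks, we may restrict the second argument $b$ to sinks with exactly one in-neighbor in $B$. Subdivide the edge from $B$ to $y_f$ by a new vertex $t_f$.

An \textit{exit} of $a\in A$ is a vertex at which some path from $a$ first meets $B$. If $a=x_f$, put $y(a)=y_f$. Otherwise, attach a new sink $y(a)$ to an exit of $a$, next to the edge used to reach that exit. In both cases $a\le y(a)$, and $a$ and $y(a)$ are in the same blocks of $G[B]$. If $a\in\beta(c)$, then all exits of $a$ are in the closure of $\beta(c)$. Note that (B1) also holds for $v\in A$.

Rank the edges from $A$ to $B$ by the first vertex above their heads, breaking ties in a fixed way. Let $z(a)$ be the head of the best edge which $a$ reaches. Then $U[z(a)]$ contains the first vertex of $U[a]\cap B$. By (B1) and (B2),
\begin{equation}\label{eq:z}
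a\in\beta(c)\text{ and }a\le c\quad\Longrightarrow\quad z(a)\le c.
\end{equation}

The vertices of $A$ with a given best edge form a connected set. Contracting each such set into the head of its edge, we can draw edges between $z(x_f)$ and $y_f$ in $G[B]$ without crossings. When $z(x_f)\ne y_f$, use this route to add a sink $y'_f$ next to $y_f$, with in-neighbors $z(x_f)$ and $t_f$. Let $B^+$ be the resulting plane dag. The old vertices have the same order, extreme paths and blocks in $B^+$ as in $G[B]$. From now on, $\Sigma$, $\cgR$, $\mu$, $K_m$ and $U^+[\,\cdot\,]$ refer to $B^+$, while hitting refers to $G$.

Let $v$ be the first vertex of $U^+[z(a)]$, and let $c=r(v)$. We say $a$ is \textit{attached} to $c$ if $c\ne x_0$ and $a$ has an exit outside $\Sigma(c)$. We need two facts.
\begin{enumerate}
\item[(A1)] If $a$ is attached to $c$, then $a\in\beta(c)$, $a\not\le c$, and $a\notin\beta(c')$ for all $c'\in\Sigma(c)$.
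\item[(A2)] If $c\ne x_0$, $a\not\le c$, $U^+[z(a)]$ meets $\Sigma(c)$, and $a$ has an exit outside $\Sigma(c)$, then $a$ is attached to $c$.
\end{enumerate}
Indeed, whenever $v\in\Sigma(c)$ with $c\ne x_0$, the vertex $c$ precedes $v$, so $z(a)\not\le c$. Then $z(a)$ and $a$ are in $\beta(c)$, and $a\not\le c$ by \eqref{eq:z}. If also $a\in\beta(c')$ with $c'\in\Sigma(c)$, then (B3) puts all exits of $a$ in $\Sigma(c)$. This gives (A1). In (A2), we have $v\in\Sigma(c)$ by (B1) and (B2), and the same argument excludes $v\in\Sigma(c')$ for $c'\in\Sigma(c)$.

Call $(a,b)$ \textit{special} if $a$ is attached to some $c$ and $b\in\Sigma(c)$.

\step{Claim 1.} If $(a,b)$ is not special, then $a\le b$ if and only if one of the following holds.
\begin{enumerate}
\item[(i)] $a$ hits $b$ in $T_L$ or in $T_R$.
\item[(ii)] There is a $c$ with $a\le c$ and $y(a),b\in\Sigma(c)$.
\item[(iii)] $y(a)$ is right of $b$ in $T_L$ and left of $b$ in $T_R$, and $b\in K_{\mu(z(a))}$.
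\end{enumerate}

\begin{proof}
Let $z$ be the exit on a path from $a$ to $b$, and suppose (i) fails. By (B4), $z$ lies in a block of $b$, and hence so does $a$. Let $\beta(c)$ be the last block of $b$ containing $a$. If $a\le c$, then \eqref{eq:z}, \eqref{eq:cell} and (B2) give (ii) or (iii). If $a\not\le c$, then $b\in\Sigma(c)$ by (B1). Also $z\notin\Sigma(c)$, since otherwise (B4) would put $z$, and $a$, in a later block. The first vertex of $U[a]\cap B$ is in $\Sigma(c)$ by (B2). So (A2) shows that $(a,b)$ is special, a contradiction.

Clearly (i) and (ii) imply $a\le b$. Assume (iii), and apply (B4) to $y(a)$ and the lowest common ancestor of $y(a)$ and $b$ in $\cgR$. We obtain a block $\beta(c)$ of $b$ containing $y(a)$, such that $y(a)$ and $b$ are not both in $\Sigma(c)$. If $a\le c$, we are done. Otherwise $U^+[z(a)]\subseteq\beta(c)$. By \eqref{eq:cell}, this set contains a sink which is not right of $b$. By (B2), this sink and $b$ are both in $\Sigma(c)$. So $y(a)\notin\Sigma(c)$, and hence $a$ has an exit outside $\Sigma(c)$. Again (A2) shows that $(a,b)$ is special.
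\end{proof}

\step{Claim 2.} The relations (i), (ii) and (iii) are good.

\begin{proof}
For (i), this is Lemma~\ref{lem:hit}. For (ii), we may take $c$ to be the lowest common ancestor of $y(a)$ and $b$ in $\cgR$. By (B3),
\begin{equation}\label{eq:depth}
\text{if $c$ is at least three levels above $y(a)$ in $\cgR$, then all exits of $a$ are in $\Sigma(c)$.}
\end{equation}
In that case $a\not\le c$. So (ii) depends only on a label of $y(a)$ and on whether the distance from $y(a)$ to $c$ is one, two or more. Lemma~\ref{lem:tree} applies.

The first half of (iii) consists of two comparisons of $y(a)$ with $b$. For the second half, use the tour of the tree in Lemma~\ref{lem:cell}. The relation $b\in K_{\mu(v)}$ is first-order definable there. So is the map from $y_f$ to $z(x_f)$, by way of the vertices $t_f$ and $y'_f$. Apply Proposition~\ref{pro:FO}.
\end{proof}

\step{Claim 3.} The relations ``$(a,b)$ is special'' and ``$(a,b)$ is special and $a\le b$'' are good.

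\begin{proof}
Let $a$ be attached to $c$, let $b\in\Sigma(c)$, and let $b'$ be the child of $c$ in $\cgR$ on the way to $b$. Let $T_L^c$ and $T_R^c$ be the restrictions of $T_L$ and $T_R$ to the vertices of $G$ in $\Sigma(c)\cup\{c\}$. We first show that $a\le b$ if and only if $a$ hits $b'$ in $T^c_L$ or $T^c_R$.

Let $w$ be the first vertex in $\Sigma(c)$ along a path from $a$ to $b$. By (A1) and (B3), the path starts outside all blocks of $b$ after $c$, and it does not meet their boundaries before $w$. So $w$ is in none of them. By (B4), $w$ is on $W_L(b)\cup W_R(b)$, and it does not come after $b'$, as $\Sigma(b')\subseteq\beta(b')$. The converse is clear.

Hang each attached $a$ as a leaf from its node of $\cgR$. Lemmas~\ref{lem:tree} and~\ref{lem:hit} now show that both relations are weakly simple.

To treat $F$, we must find a single place in $\cgR$ for each $f$. Suppose $x_f$ is attached to $c$. Then $y_f\in\beta(c)$, so $y_f$ is a descendant of $r(c)$. If $y_f\in\Sigma(c)$, then $r(y_f)=c$ by (A1). Otherwise, by \eqref{eq:depth}, $y_f$ has at most two proper ancestors strictly below $r(c)$: a sibling $c_1$ of $c$, and a child of $c_1$. We will color $\cgR$ with boundedly many colors so that $c$ always differs from $r(c)$ and from these two nodes.

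The parity of depth takes care of everything except $c_1$. Let $\Omega(c)$ consist of the vertices $v\in B^+$ for which the first vertex of $U^+[v]$ is in $\Sigma(c)$. For nodes of a given depth these sets are disjoint, and $\Omega(c)\cup\{c\}$ is connected. Join two such nodes when an edge of $B^+$ joins their sets. The edge $z(x_f)y'_f$ shows that $c$ is joined to $c_1$.

Given any $n$ nodes of this depth, select each with probability $1/2$. Then discard every selected node $c$ which lies in $\Omega(c')$ for a selected $c'$. The remaining sets $\Omega(c)\cup\{c\}$ are disjoint, so by planarity at most $3n$ joins survive. Apart from at most $n$ joins with $c\in\Omega(c')$, each join survives with probability at least $1/16$. So any $n$ nodes span at most $49n$ joins, and the coloring exists.

Fix a color. If $x_f$ is attached to a node of this color, hang $f$ from that node. Otherwise hang $f$ from $r(y_f)$. Let $c$ have the fixed color. By the choice of the coloring, $y_g\in\Sigma(c)$ implies that $g$ hangs below $c$. Moreover, if $g$ is below a child $b'$ of $c$ in $\cgR$, then so is $y_g$. If $g$ hangs directly from $c$ and $y_g\in\Sigma(c)$, then $r(y_g)=c$.

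So for $x_f$ attached to $c$, both relations are decided at the node $c=f\wedge g$, by labels and by hitting in $T_L^c$ and $T_R^c$. The children of $c$ with two roles are edges $x_fy_f$ from sources outside these trees into them. Lemma~\ref{lem:hit}, (S4) and Lemma~\ref{lem:tree} complete the proof.
\end{proof}

The three claims prove Lemma~\ref{lem:core}, and with it the planar case of Proposition~\ref{pro:ties}.

\subsection{Surfaces}

We cut the surface along directed paths, in the spirit of Thorup's separators~\cite{Thorup}. Let $G$ be connected, unfolded, and cellularly embedded in a surface of bounded Euler genus. Give each vertex of $B_i$ an in-neighbor in $A_i\cup B_i$ as its parent. For $i\ge1$, give each vertex of $A_i$ an out-neighbor in $A_i\cup B_{i-1}$ as its parent. This defines a spanning tree, and each of its root paths meets each layer in a directed path.

By the tree--cotree decomposition, there is a subgraph $K$, consisting of boundedly many root paths and boundedly many other edges, such that cutting along $K$ gives a disk. We may require $K$ to contain boundedly many prescribed vertices.

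\begin{proof}[Proof of Proposition~\ref{pro:ties}]
Fix $i$. As in the Reduction, it suffices to show that ``$x_f\in A_i$ and $x_f\le y_g$'' is simple on the ties with $x_f\in A_i$ or $y_f\in B_{i-1}\cup B_i$. Only boundedly many of these ties meet $K$, and (S2) disposes of them. Paths avoiding $K$ are covered by the planar case.

The copies of the vertices of $B_{i-1}\cup A_i\cup B_i$ on the boundary of the disk split into boundedly many intervals, each of which is a directed path. Fix two such intervals $Q'$ and $Q''$, possibly equal. Let $p(f)$ be the first vertex of $Q'$ which $x_f$ reaches by a path $O_f$ through the open disk. Let $q(f)$ be the last vertex of $Q''$ which reaches $y_f$ by a path $I_f$ through the open disk. If a path from $x_f$ to $y_g$ first meets $K$ in $Q'$ and last meets it in $Q''$, then
\begin{equation}\label{eq:pq}
p(f)\le q(g)\quad\text{in $G$.}
\end{equation}
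Conversely, \eqref{eq:pq} implies $x_f\le y_g$. So we need a simple relation which contains \eqref{eq:pq} and is contained in the tie relation. Note that \eqref{eq:pq} is a single comparison of positions on $Q''$, so it is weakly simple. Hence we may assume that both $p(f)$ and $q(f)$ exist for all ties considered.

Suppose $Q'=Q''$, or that they run in opposite directions around the disk. Take the interior of the disk together with $Q'$ and $Q''$. If $Q'\ne Q''$, add an edge from each $p\in Q'$ to the first $q\in Q''$ with $p\le q$ in $G$, when there is one. These edges can be drawn outside the disk without crossings. We obtain a planar dag whose paths all yield paths of $G$, and the planar case gives the required relation.

Now suppose they are distinct and run in the same direction. Write $f\lhd g$ if $p(f)$ precedes $p(g)$, $q(f)$ precedes $q(g)$, and \eqref{eq:pq} holds. Let $\gamma_f$ be the curve formed by $I_f$, the edge $x_fy_f$ and $O_f$. If $f\lhd g$, then the ends of $\gamma_f$ and $\gamma_g$ alternate, so the curves meet. By the choice of $p$ and $q$, we have $I_f\cap I_g=O_f\cap O_g=\emptyset$. Also $I_g\cap O_f=\emptyset$, as otherwise $q(g)<p(f)$. Hence $O_g$ meets $I_f$.

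Suppose $e\lhd f\lhd g$. Following $I_f$ and then $O_g$ gives a path from $q(f)$ to $p(g)$ through the open disk, and this path must meet $\gamma_e$. If it meets $I_e$, we contradict the choice of $q(e)$. If it meets $O_e$, then $q(f)<p(e)$, contrary to $e\lhd f$. So the ties split into two classes with no $\lhd$ inside either.

Split each class again according to whether $p(f)\le q(f)$. In a class where this holds, the failure of \eqref{eq:pq} would give $g\lhd f$. In a class where it fails, \eqref{eq:pq} would give $f\lhd g$. So \eqref{eq:pq} is constant on each of the four classes, and it is simple by (S4).
\end{proof}

\subsection{Vortices}

A graph is \textit{$k$-almost embeddable} if, after deleting at most $k$ vertices, it is the union of a graph $G_0$ embedded in a surface of Euler genus at most $k$ and at most $k$ disjoint \textit{vortices}. A vortex meets $G_0$ in vertices $z_1,\dots,z_m$, which lie in this order on the boundary of a disk. These disks are disjoint, and their interiors avoid $G_0$. The vortex has a path-decomposition $(S_1,\dots,S_m)$ with $z_j\in S_j$ and $|S_j|\le k$.

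\begin{proposition}\label{pro:vortex}
The order of a $k$-almost embeddable dag is weakly simple.
\end{proposition}

\begin{proof}
As before, we may ignore the deleted vertices and assume that $G$ is connected. By repeating bags, we may put all vertices of a vortex on the boundary of its disk. Then $S_j$ meets every vortex edge between $\{z_1,\dots,z_j\}$ and the rest.

In each disk, add a source with an edge to every vertex of the vortex. Unfold the resulting embedded dag, and choose $K$ as above so that it contains the new sources. Two vertices of a vortex are at most two layers apart. So every path of $G$ stays within boundedly many layers.

Consider one root path in $K$, and its intersections with the layers in one residue class modulo a large constant. These are directed paths, and each vertex reaches at most one of them and is reached from at most one. So $a$ reaches $b$ through one of them exactly when they use the same path and a single comparison of positions holds. Thus paths meeting $K$ give a weakly simple relation, and we may delete $K$.

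Now $G_0$ is drawn in a disk. Sliding along the edges from the new sources, we bring the set $Z$ of vortex vertices to its boundary. The order of $Z$ is a concatenation of boundedly many intervals of vortices. Hence for each arc $J$ of $Z$ there is a bounded set $S(J)\subseteq Z$ meeting all vortex edges between $J$ and $Z-J$. Let $C$ and $M$ be the orders of $G_0$ and $G$, restricted to $Z$. Then $C$ is transitive and Monge. We call a pair in $C$ a \textit{jump}. A pair is in $M$ exactly when it is joined by a \textit{route}, that is, a sequence of jumps and vortex edges.

\step{Claim 4.} $M$ is tame.

\smallskip
Let $X$ and $Y$ be disjoint arcs. We find a bounded set $S$ such that, if $x\in X$ and $y\in Y$ are joined by a route but by no route meeting $S$, then some route between them has a jump from $X$ to $Y$. For the cell given by Lemma~\ref{lem:monge}, a row of $M$ then depends only on the vertices of $S$ it reaches and on whether it reaches a non-zero row of $C$ in that cell. This will prove the claim.

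Let $W$ be one of the two arcs between $X$ and $Y$, ordered from $X$ toward $Y$. Let $x^*p^*$ be a jump from $X$ to $W$ with $p^*$ last, and let $V$ be the part of $W$ up to $p^*$. Let $q_0e_0$ be a jump from $V$ to a vertex outside $X\cup V$ with $q_0$ first. Let $V_0$ be the part of $V$ before $q_0$, with $V_0=V$ if there is no such jump. Let $S$ be the union of $S(X)$ and the sets $S(V)$ and $S(V_0)$ for both choices of $W$.

Take a shortest route from $x$ to $y$. It leaves $X$ for the last time by a jump $x'p$. Suppose $p\notin Y$, so that $p\in V$ for one choice of $W$. The route later leaves $V$ by a jump $qe$ with $e\notin X\cup V$, so $q_0$ exists. If $p\in V_0$, the route leaves $V_0$ by a jump ending in $V-V_0$. Combined with $q_0e_0$, this gives a jump from $V_0$ to $e_0$, contrary to the choice of $q_0$. So $p$ is not before $q_0$.

We now use repeatedly that $C$ is transitive and Monge. The jumps $x'p$ and $q_0e_0$ give a jump $x'e_0$. If $x'\ne x^*$, then $x^*p^*$ crosses $x'e_0$, or crosses or shares its head with $x'p$. So in all cases $x'p^*$ is a jump. With $qe$, it gives the jump $x'e$, which shortens the route. This contradiction proves Claim~4.

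\medskip
Let $X(a)$ be the set of vertices of $Z$ which $a$ reaches in $G_0$, and let $Y(b)$ be defined dually. By planarity, the non-empty sets $X(a)$ are non-piercing, and no jump leaves the hull $J$ of $X(a)$. So a path from $a$ which visits $Z-J$ meets $S(J)$.

It follows that $a\le w$ is weakly simple for $w\in Z$. For $w\in J$, use Lemma~\ref{lem:NP}. For $w\notin J$, test $M(s,w)$ for the boundedly many $s\in S(J)$ with $a\le s$. Dually, $w\le b$ is weakly simple.

Finally, suppose $a\le b$ holds in $G$ but not in $G_0$. Then $X(a)$ and $Y(b)$ are non-empty, disjoint, and do not alternate. So the hull of one of them avoids the other. If the hull $J$ of $X(a)$ avoids $Y(b)$, then $a\le s\le b$ for some $s\in S(J)$. This condition is weakly simple, and so is its dual. The order of $G_0$ is covered by Proposition~\ref{pro:ties}.
\end{proof}

\subsection{Clique-Sums}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
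Root the tree-decomposition. Hang each element $v$ of $P$ as a leaf from the highest node whose bag contains it, and put $S_v=\{v\}$. For any other node $x$, let $S_x$ be the intersection of its bag with the bag of its parent. Enumerate each non-empty $S_x$ as $s_1(x),\dots,s_k(x)$, allowing repetitions, where we assume $k\ge1$.

Classify the leaves $v$ below $x$ by the pair of sets $\{s\in S_x:v\le s\}$ and $\{s\in S_x:s\le v\}$. Since $S_x$ separates these leaves from the other elements, this is a system of classes. For distinct $u$ and $v$, we have $u\le v$ in $P$ if and only if
\[
u\le s_i(u')\le s_j(v')\le v\quad\text{for some $i$ and $j$.}
\]
The outer two inequalities can be determined by Lemma~\ref{lem:tree}(2).

In the torso at a node $t$, direct each edge with comparable ends upward and drop the others. The order of this dag is the restriction of $P$ to the bag, since a path which leaves the bag returns through the same adhesion set. For each child $x$ of $t$, the pair $(s_i(x),s_j(x))$ is a tie of the torso. By Proposition~\ref{pro:ties}, the relation $s_i(x)\le s_j(x')$ on the children of $t$ is simple. Lemma~\ref{lem:tree}(1) completes the proof.
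\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
By the theorem of Robertson and Seymour~\cite{RS}, there is a $k=k(t)$ such that the cover graph has a tree-decomposition of adhesion at most $k$ with $k$-almost embeddable torsos. Repeat the preceding proof, discarding nodes with no element below them. Each node then has at most $n$ children. By Proposition~\ref{pro:vortex}, the relation $s_i(x)\le s_j(x')$ is a Boolean function of boundedly many comparisons $\alpha(x)<\beta(x')$. We may assume that no value of $\alpha$ equals a value of $\beta$.

On the children with $\beta(x)<\alpha(x)$, such a comparison is an interval order. On the remaining children, its negation is the dual of an interval order. Between the two classes it is weakly simple. An interval order with at most $n$ elements has dimension $O(\log\log n)$~\cite{FHRT}. So each comparison has a Boolean realizer of size $O(\log\log n)$, and after padding, all of these use the same Boolean function. Only boundedly many functions therefore occur at the nodes, and the proof of Lemma~\ref{lem:tree}(1) gives $O_t(\log\log n)$ orders in total.
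\end{proof}

\section{Closing Comments and Open Problems}\label{sec:close}

Our proofs never use that the edges are covers. So both theorems hold for reachability in any dag whose underlying graph satisfies the hypothesis.

We set out to prove the following statement, and we have proved it only for $t\le7$.

\begin{conjecture}\label{con:minor}
For every $t$, posets with $K_t$-minor-free cover graphs have bounded Boolean dimension.
\end{conjecture}

The factor $\log\log n$ enters at just one point. For torsos with vortices, Proposition~\ref{pro:vortex} gives weak simplicity, and we pay for converting it with the dimension of an interval order. Conjecture~\ref{con:minor} would follow if Proposition~\ref{pro:ties} could be extended to almost embeddable graphs. The conversion cannot be made free in general, since interval orders are weakly simple and, by Ramsey's theorem, have unbounded Boolean dimension.

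The remaining conjecture of~\cite{AFB} asserts that, when the cover graph excludes a fixed minor, large dimension forces a large standard example. It is listed as open in~\cite{PD2}, and our results do not settle it. Lemma~\ref{lem:core} describes the comparabilities between consecutive layers of an unfolding exactly, and we hope this description will be useful there as well.

\end{document}
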